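\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bfz}{\mathbb Z}
\newcommand{\bfc}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title{On the monodromy of sandwiched surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the monodromy of a smoothing of a sandwiched surface
singularity has finite order in the smooth mapping class group of the
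Milnor fiber if and only if the smoothing admits a simultaneous
resolution after a finite base change. We obtain the resolution from the
isotopy by means of Seiberg--Witten invariants of families.
\end{abstract}
\maketitle

\section{Introduction}

A smoothing of a normal surface singularity produces two objects of smooth
4--dimensional topology: the Milnor fiber $M$, and the monodromy
$\psi\in\pi_0\Diff(M,\partial M)$. Gauge theory has been very effective in
the study of the first. It restricts the singularities for which $M$ can
be a rational homology ball, through Donaldson's theorem \cite{SSW} and
through correction terms and the $\overline\mu$ invariant \cite{St}, and
the classification of these singularities has recently been completed
\cite{BPSS}. Much less is known about the second.

If the smoothing admits a simultaneous resolution after a finite base
change, then $\psi$ has finite order. This is the case for every smoothing
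of a rational double point \cite{Br}. For a general rational singularity
it is the case exactly on one component of the deformation space, the
\emph{Artin component} \cite{Ar}. Konno, Lin, Mukherjee and
Mu\~noz-Ech\'aniz asked whether, conversely, the lack of a simultaneous
resolution forces $\psi$ to have infinite order
\cite[Question~2.19]{KLMM1}. They answered this for equivariant smoothings
of quasi-homogeneous minimally elliptic singularities \cite{KLMM1} and for
weighted homogeneous hypersurfaces \cite{KLMM2}; see also the work of Kang,
Park and Taniguchi \cite{KPT}. In these results the link is Seifert fibered
and a power of $\psi$ is the Dehn twist along it. The proofs rely on the
circle action, which a general link does not have.

For rational singularities homology gives no information about the
question, since $M$ is negative definite and so $\psi$ always has finite
order on $H_2(M;\bfz)$. We answer the question for all smoothings of
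\emph{sandwiched} singularities, that is, of those which map birationally to
a smooth surface. This class contains every rational singularity with
reduced fundamental cycle \cite{Sp}, and its resolution graphs can have any
number of nodes.

\begin{thm}\label{t:main}
Let $\psi$ be the monodromy of a smoothing of a sandwiched surface
singularity. The following are equivalent.
\begin{itemize}
\item $\psi$ has finite order in $\pi_0\Diff(M,\partial M)$.
\item The smoothing admits a simultaneous resolution after a finite base
change, that is, it lies on the Artin component.
\end{itemize}
\end{thm}

The statement is special to the smooth category.

\begin{cor}\label{c:exotic}
Suppose that a smoothing of a sandwiched singularity does not lie on the
Artin component, and that $M$ is simply connected. Then a power of $\psi$ is
topologically isotopic to the identity rel $\partial M$ and has infinite
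order in $\pi_0\Diff(M,\partial M)$.
\end{cor}
\begin{proof}
A power of $\psi$ acts trivially on the definite lattice $H_2(M;\bfz)$. As
$M$ is simply connected and $\partial M$ is a rational homology sphere, this
power is topologically isotopic to the identity rel boundary by the theorem
of Orson and Powell \cite{OP}. Now apply Theorem~\ref{t:main}.
\end{proof}

\begin{rem}
Examples are plentiful. Suppose that the fundamental cycle is reduced and
that the minimal resolution contains a $(-4)$--curve and at least one other
curve. The rational blow--down along the $(-4)$--curve is a simply connected
Milnor fiber which does not belong to the Artin component,
cf.~\cite{KSB}. On the other hand, Theorem~\ref{t:main} does not assume that
the smoothing comes from a partial resolution in this way. It applies, for
instance, to the counterexamples to Koll\'ar's conjecture found by Park and
Shin \cite{PS}.
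\end{rem}

Theorem~\ref{t:main} follows from a more precise result, which exhibits the
resolution. After a base change the smoothing extends to a projective
family $\cS$ whose smooth fibers are blow--ups of $\PP^2$ at $n$ moving
points, and these points collide in the central fiber. Blowing up the
corresponding $n$ sections one after the other gives a smooth family $\cS'$,
whose central fiber depends on the order of the blow--ups. (For the details
see Section~\ref{s:sand}.)

\begin{thm}\label{t:res}
Order the points so that the degrees of their exceptional classes, with
respect to a relatively ample line bundle on $\cS$, are non-increasing. If
the monodromy of the singular point of $\cS$ is trivial in
$\pi_0\Diff(M,\partial M)$, then the birational map
$\cS'\dashrightarrow\cS$ is a morphism, and it is a simultaneous resolution.
\end{thm}

In the proof an isotopy from $\psi$ to the identity closes $\cS'$ up to a
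bundle over $S^2$. Wall crossing imposes linear relations on the cubic form
of the total space. Contracting this cubic form with the ample class gives
a semidefinite quadratic form, which measures the failure of
$\cS'\dashrightarrow\cS$ to be a morphism. The relations force this
quadratic form to vanish.

Several ingredients are taken from earlier work. The description of
smoothings by colliding points is due to de Jong and van Straten
\cite{dJvS}. Kronheimer \cite{Kr} and Smirnov \cite{Sm} used
Seiberg--Witten invariants of families, together with Taubes' estimate, to
study degenerations of surfaces. The first relation of
Proposition~\ref{p:rel} is the counterpart of a relation found by Baraglia
for families of definite manifolds \cite{Ba}. The neck stretching in
Section~\ref{s:sw} follows Kronheimer and Mrowka \cite{KM}.

We do not settle the question of \cite{KLMM1} for rational singularities
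which are not sandwiched, or for non-rational singularities. The argument
uses the map to $\PP^2$ in an essential way.

\section{Sandwiched singularities}\label{s:sand}

Let $f\colon\cX\to\Delta$ be a smoothing of a normal surface singularity
$X$. Here $\cX$ is cut out by a closed Milnor ball, and $\Delta$ is a small
closed disk, which we shrink whenever needed. The boundaries of the fibers
form a bundle over all of $\Delta$, which has a unique trivialization up to
homotopy. Hence the bundle over $\partial\Delta$ has a monodromy
$\psi\in\pi_0\Diff(M,\partial M)$. It is trivial if and only if there is a
smooth $M$--bundle $\cX^\flat\to\Delta$ which agrees with $\cX$ over
$\partial\Delta$ and near the boundaries of all the fibers. The base change
$t\mapsto t^N$ replaces $\psi$ with $\psi^N$. A \emph{simultaneous
resolution} is a proper map $\widetilde\cX\to\cX$ such that $\widetilde\cX$
is smooth over $\Delta$ and each of its fibers is the minimal resolution of
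the corresponding fiber of $\cX$.

\begin{defn}
The singularity $X$ is \emph{sandwiched} if it is isomorphic to a singular
point of the blow--up of $(\bfc^2,0)$ along a complete ideal cosupported at
the origin.
\end{defn}

Sandwiched singularities are rational \cite{Sp}. By compactifying and
resolving the other singular points of the blow--up, we get a normal
projective surface $S_0$ whose only singularity is $X$, together with a
birational morphism $\pi_0\colon S_0\to\PP^2$ which is an isomorphism away
from one point $o\in\PP^2$. Fix a smooth cubic curve and a line which miss
$o$, and an open ball $U\ni o$ whose closure is disjoint from both.

\begin{lem}\label{l:glob}
There is a flat projective family $\cS\to\Delta$ with central fiber $S_0$,
which is isomorphic to the given smoothing near the singular point and is
smooth elsewhere. The map $\pi_0$ extends to a morphism
$\pi\colon\cS\to\PP^2\times\Delta$, which is birational on every fiber and
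is an isomorphism over $(\PP^2-U)\times\Delta$.
\end{lem}
\begin{proof}
The group $H^2(S_0,T_{S_0})$ is dual to
$\operatorname{Hom}(T_{S_0},\omega_{S_0})$. An element of the latter
restricts on any line missing $o$ to a section of $\cO(-4)\oplus\cO(-5)$,
hence it is zero. The vanishing of $H^2(S_0,T_{S_0})$ implies that the map
from the versal deformation space of $S_0$ to that of $X$ is smooth
\cite{Wa,Ma}. Therefore the given smoothing extends to a deformation $\cS$
of $S_0$.

Since $X$ is rational, $R\pi_{0*}\cO_{S_0}=\cO_{\PP^2}$. In particular
$H^2(S_0,\cO)=0$, so line bundles extend to $\cS$, and $\cS$ is projective
over $\Delta$. For $H=\pi_0^*\cO(1)$ we have $H^1(S_0,H)=0$, so the three
sections of $H$ extend as well, and they define $\pi$. It is birational on
the fibers because $H^2=1$, and the last assertion holds for small $\Delta$.
\end{proof}

Near $t=0$ we may regard $\cS$ as a projective scheme over $\bfc\{t\}$. Its
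geometric generic fiber is the blow--up of $\PP^2$ at $n$ possibly
infinitely near points $p_1,\ldots,p_n$. After a finite base change, which
we assume from now on, all of them are defined over the fraction field of
$\bfc\{t\}$. Let $E_1,\ldots,E_n$ denote the total transforms of the
exceptional curves in a fiber $S_t$ with $t\neq0$. Fix a relatively ample
line bundle $A$ on $\cS$ and write
\[
A=dH-\sum_j m_jE_j,\qquad m_j=A\cdot E_j>0 .
\]
If $p_j$ is infinitely near to $p_i$, then $E_i-E_j$ is effective and so
$m_i>m_j$. Hence the blow--ups can be performed in an order for which
\begin{equation}\label{e:order}
m_1\geq m_2\geq\ldots\geq m_n .
\end{equation}
Fix such an order. By properness $p_1$ extends to a section of
$\PP^2\times\Delta$. Blow up this section, extend $p_2$ to a section of the
result, and continue. We obtain a \emph{smooth} projective family
$\cS'\to\Delta$. It is isomorphic to $\cS$ over $\Delta-\{0\}$, and also
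over $(\PP^2-U)\times\Delta$. We denote the common preimage of
$(\PP^2-U)\times\Delta$ in $\cS$ and $\cS'$ by $\cN$.

Replacing $A$ with a multiple, and then adding a large multiple of $H$, does
not affect \eqref{e:order}. So we may assume that $A$ is relatively very
ample, that $d>\sum m_j$, and that its smooth members have positive genus. A
general member $\cC\subset\cS$ of $|A|$ misses the singular point, and is a
smooth family of connected curves over $\Delta$. We choose the Milnor ball
$\cX\subset\cS$ to be disjoint from $\cC$ and from $\cN$.

By blowing up points in the central fiber of the smooth surface $\cC$,
outside $\cN$, we resolve the rational map $\cC\dashrightarrow\cS'$ and get
morphisms
\begin{equation}\label{e:rho}
\cC\xleftarrow{\ \rho\ }\widetilde\cC\xrightarrow{\ u\ }\cS' .
\end{equation}

\begin{lem}\label{l:crit}
Suppose that $u^*E_j$ has degree zero on every $\rho$--exceptional curve,
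for every $j$. Then $\cS'\dashrightarrow\cS$ is a morphism, and it is a
simultaneous resolution.
\end{lem}
\begin{proof}
A $\rho$--exceptional curve is mapped to a point of $\PP^2$, so $u^*H$ also
has degree zero on it. Since $H$ and the $E_j$ span the Picard group of
$S_0'$, the curve is contracted by $u$. Consequently the divisor
$\cC'=u(\widetilde\cC)$ meets $S'_0$ in an irreducible curve. The
self-intersection of $\cC'|_{S'_0}$ is $A^2>0$, so $\cC'$ is nef on $S'_0$.
On the other fibers it is ample.

Let $p\colon W\to\cS$ and $q\colon W\to\cS'$ be a common resolution. Both
central fibers are irreducible and meet $\cN$, so $\cS'\dashrightarrow\cS$
is an isomorphism in codimension one. Hence $D=p^*\cC-q^*\cC'$ is
exceptional for both $p$ and $q$. The divisor $D$ is $q$--nef and $-D$ is
$p$--nef, so $D=0$ by the negativity lemma \cite[Lemma~3.39]{KoM}. As $\cC$
is relatively ample, every curve contracted by $q$ is then contracted by
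$p$. Thus $p$ factors through a morphism $\cS'\to\cS$.

This morphism is an isomorphism for $t\neq0$ and a resolution for $t=0$. A
contracted $(-1)$--curve in $S'_0$ would deform to a curve of $A$--degree
zero in the nearby fibers, which is impossible. So the resolution is minimal.
\end{proof}

\section{Seiberg--Witten invariants of families}\label{s:sw}

Let $S$ be a blow--up of $\PP^2$, with canonical class $K$. The
\emph{forward cone} is the component of the set of classes of positive
square which contains $H$. Let $\cZ\to S^2$ be a smooth fiber bundle with
fiber $S$, with vertical tangent bundle $T$, and put $p_1=p_1(T)$. For
$L\in H^2(S;\bfz)$ let $c=2L-K$, and choose a lift
$\hat c\in H^2(\cZ;\bfz)$ of $c$ which reduces to $w_2(T)$ mod 2. It defines
a spin$^c$ structure on $T$. The index bundle of the family of Dirac
operators has rank and degree
\[
\chi(L)=1+\tfrac12(L^2-K\cdot L)\qquad\text{and}\qquad
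\tfrac1{48}(\hat c^{\,3}-p_1\hat c),
\]
where classes of degree six are evaluated on $[\cZ]$.

For a metric $g$ on $S$, let $\omega_g$ be the self-dual harmonic form of
$L^2$--norm one whose class is in the forward cone. We write the
Seiberg--Witten equations for a connection $B$ on the determinant line and a
spinor $\phi$ as
\[
D_B\phi=0,\qquad iF_B^+=q(\phi)+\eta .
\]
Here $\eta$ is a real self-dual form and $|q(\phi)|^2=\frac18|\phi|^4$. The
pair $(g,\eta)$ is in the \emph{positive chamber} if
$\langle\eta,\omega_g\rangle>2\pi\,c\cdot[\omega_g]$, and in the
\emph{negative chamber} if the opposite strict inequality holds. All norms
and inner products below are those of $L^2$.

Suppose that $\chi(L)=0$. Then the moduli space over $S^2$ has expected
dimension zero, and a family of pairs $(g,\eta)$ lying in one chamber
defines an integer $SW^{\pm}(L)$, which depends only on the chamber.
Conjugation gives $SW^-(L)=\pm SW^+(K-L)$, where the lift $-\hat c$ is used
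for $K-L$. We need the following two results. The first is the wall
crossing formula for families, in the present special case.

\begin{thm}[Li--Liu \cite{LL}, see also \cite{BK}]\label{t:wall}
If $\chi(L)=0$, then
\[
SW^+(L)-SW^-(L)=\pm\tfrac1{48}(\hat c^{\,3}-p_1\hat c). \qed
\]
\end{thm}

\begin{thm}[Taubes \cite{Ta}]\label{t:taubes}
Let $\omega$ be a symplectic form on $S$ with canonical class $K$, let $g$
be a compatible metric, and let $B_0$ be the canonical connection on
$K^{-1}$. If $L\cdot[\omega]<0$, then the equations with
$\eta=iF_{B_0}^++r\omega$ have no solution for large $r$. The bound on $r$
is uniform in compact families of $(\omega,g)$. \qed
\end{thm}

The next estimate is the standard curvature inequality (cf.~\cite{Le}) with
the perturbation retained. We write $s_g$ for the scalar curvature.

\begin{lem}\label{l:est}
Suppose that
\begin{equation}\label{e:small}
-2\pi\,c\cdot[\omega_g]-\tfrac1{\sqrt8}\|s_g\|
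>\|\eta\|-\langle\eta,\omega_g\rangle .
\end{equation}
Then $(g,\eta)$ is in the positive chamber, and the equations have no
solution.
\end{lem}
\begin{proof}
The first claim is immediate. For a solution the Weitzenb\"ock formula gives
\[
0=\|\nabla_B\phi\|^2+\tfrac14\int s_g|\phi|^2+2\|q(\phi)\|^2
+2\langle\eta,q(\phi)\rangle ,
\]
and hence $\|q(\phi)\|\leq\frac1{\sqrt8}\|s_g\|+\|\eta\|$. Pairing the
curvature equation with $\omega_g$, we also get
$\|q(\phi)\|\geq\langle\eta,\omega_g\rangle-2\pi\,c\cdot[\omega_g]$. These
two inequalities contradict \eqref{e:small}.
\end{proof}

We now prove a vanishing result for families which are symplectic over one
hemisphere only. Write $S^2=D_1\cup D_2$ as the union of two hemispheres.

\begin{prop}\label{p:van}
Suppose that $\chi(L)=0$ and that the following hold.
\begin{itemize}
\item Over $D_1$ the fibers carry a smooth family of symplectic forms
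$\omega_t$, with canonical class $K$ and with constant class $[\omega]$ in
the forward cone.
\item Over $D_2$ the fibers contain a smooth family of embedded closed
connected oriented surfaces $\Sigma_t$, of genus $h\geq1$ and
self-intersection zero. For $t$ on the equator, $\omega_t$ is positive on
$\Sigma_t$.
\item $L\cdot[\omega]<0$ and $L\cdot[\Sigma]<0$.
\end{itemize}
Then $SW^+(L)=0$.
\end{prop}
\begin{proof}
We construct a family of pairs $(g,\eta)$ in the positive chamber for which
there are no solutions.

\emph{Step 1: the neck.} Give $\Sigma$ a metric of constant curvature and of
area $a=[\omega]\cdot[\Sigma]$. As $D_2$ is contractible, there is a family
of tubular neighborhoods $j_t\colon\Sigma\times D\to\cZ_t$ of $\Sigma_t$ for
$t\in D_2$, where $D$ is a disk. Apply Moser's argument on $\Sigma$, and
then the symplectic neighborhood theorem, to the loop $j_t$ over the
equator. Both constructions work with parameters, since the auxiliary
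choices in them form contractible spaces. After shrinking $D$, they give a
homotopy to a loop of embeddings which are symplectic for the product form
on $\Sigma\times D$. We insert this homotopy into a collar of $D_2$, and so
assume that $j_t$ is symplectic for $t$ on the equator.

Choose a metric on $D$ which has the given area form and contains a flat
cylinder. Choose metrics $g_t$, $t\in S^2$, which are compatible with
$\omega_t$ over $D_1$ and equal to the product metric on
$j_t(\Sigma\times D)$ over $D_2$. For $t\in D_2$ and $R\geq0$, let $g_{t,R}$
be obtained by lengthening the cylinder so that its area grows by $R$. On
the equator $g_{t,R}$ is compatible with a symplectic form $\omega_{t,R}$ in
the class $[\omega]+R\,PD[\Sigma]$. Note that $L\cdot[\omega_{t,R}]<0$ for
all $R\geq0$.

\emph{Step 2: the curvature inequality over $D_2$.} The adjunction formula
gives
\[
c\cdot[\Sigma]=2L\cdot[\Sigma]-(2h-2)\leq-2h .
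\]
Let $g=g_{t,R}$, and let $\kappa$ be the harmonic representative of $c$.
Integrating over the copies of $\Sigma$ in the neck, we get
$\|\kappa\|^2\geq4h^2R/a$. Since $b^+(S)=1$, we have
$\|\kappa\|^2=2(c\cdot[\omega_g])^2-c^2$. The scalar curvature on the neck
is $-4\pi(2h-2)/a$. Therefore, uniformly for $t\in D_2$,
\begin{align*}
4\pi^2(c\cdot[\omega_g])^2&\geq 2\pi^2(2h)^2R/a-O(1),\\
\tfrac18\|s_g\|^2&=2\pi^2(2h-2)^2R/a+O(1).
\end{align*}
For large $R$ it follows that $2\pi|c\cdot[\omega_g]|>\frac1{\sqrt8}\|s_g\|$
on all of $D_2$. In particular $c\cdot[\omega_g]$ has constant sign there.
On the equator $\omega_g$ is a positive multiple of $\omega_{t,R}$, so for
large $R$ this sign is negative. Fix such an $R$. The left side of
\eqref{e:small} is then positive for $g=g_{t,R}$ and all $t\in D_2$.

\emph{Step 3: the perturbations.} Insert three annuli between $D_1$ and
$D_2$, over which the bundle is pulled back from the equator. Let $r$ be
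large, and let $\lambda\in[0,1]$ denote the radial coordinate of each
annulus, increasing towards $D_2$.

Over $D_1$ use $g_t$ and Taubes' perturbation for $\omega_t$. Over the first
annulus use $g_{t,\lambda R}$ and Taubes' perturbation for
$\omega_{t,\lambda R}$. These pairs are in the positive chamber, and by
Theorem~\ref{t:taubes} they admit no solutions.

From here on use the metrics $g_{t,R}$. Over the second annulus take
\[
\eta=(1-\lambda)\,iF_{B_0}^++r\omega_{t,R}.
\]
The component of $\eta$ orthogonal to $\omega_g$ is bounded independently of
$r$, so the right side of \eqref{e:small} is $O(1/r)$. Over the third
annulus take $\eta=(1-\lambda)r\omega_{t,R}$, and over $D_2$ take $\eta=0$.
In these two cases the right side of \eqref{e:small} is zero. By Step~2,
inequality \eqref{e:small} holds in all three cases once $r$ is large, and
Lemma~\ref{l:est} completes the proof.
\end{proof}

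\section{A relation between the monodromy and the cubic form}

We return to the families $\cS$ and $\cS'$ of Section~\ref{s:sand}, and
assume that the monodromy of $\cX\subset\cS$ is trivial.

First we make two curves have self-intersection zero. Let $\cC^+=\cC$, and
let $\cC^-\subset\cN$ be the constant family given by the cubic curve fixed
earlier. Choose $A^2$ disjoint sections in $\cC^+-\cC^-$ and nine disjoint
sections in $\cC^--\cC^+$, all in the interior of $\cN$ and away from the
fixed line. Blow them up in both $\cS$ and $\cS'$. We keep the notation
$\cS,\cS',\cN,\cC^\pm$ for the resulting families and strict transforms, and
$S$ for a smooth fiber. Let $G^+$ and $G^-$ be the sums of the exceptional
classes of the two sets of sections. The fibers of $\cC^\pm$ have positive
genus, self-intersection zero, and classes
\[
\Sigma^+=A-G^+,\qquad\Sigma^-=3H-G^- .
\]
The canonical class is $K=-3H+\sum E_j+G^++G^-$. These blow--ups take place
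inside $\cN$, so they affect neither $\widetilde\cC$ nor the hypothesis of
Lemma~\ref{l:crit}.

Replacing $\cX\subset\cS$ with $\cX^\flat$ gives a smooth fiber bundle
$\cS^\flat\to\Delta$. It contains $\cN$ and $\cC^\pm$, and it agrees with
$\cS'$ over $\partial\Delta$. Define
\[
\cZ=\cS'\cup(-\cS^\flat)\longrightarrow D_1\cup D_2=S^2,
\]
oriented by the complex structure of $\cS'$. The two copies of $\cN$ glue to
the double of a trivial bundle, so they form a product $N\times S^2\subset\cZ$
with $N$ connected. Since $S$ is simply connected, every $x\in H^2(S;\bfz)$
has a unique lift $\hat x\in H^2(\cZ;\bfz)$ which vanishes on
$\{pt\}\times S^2\subset N\times S^2$. The class $\hat K$ reduces to
$w_2(T)$, as the two agree on the fiber and on this section. Put
\[
\xi_j=\hat E_j,\qquad\xi=\xi_1+\ldots+\xi_n,\qquad
P(z)=z^3-p_1z\quad(z\in H^2(\cZ;\bfz)).
\]

\begin{lem}\label{l:outer}
Let $y$ be $H$ or the exceptional class of one of the additional sections.
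Then $\hat y\,\hat x\,\hat x'=0$ for all $x,x'\in H^2(S;\bfz)$, and
$p_1\hat y=0$.
\end{lem}
\begin{proof}
The class $y$ is represented by a sphere $Y\subset N$, and $\hat y$ is
Poincar\'e dual to $Y\times S^2$. The restrictions of $\hat x$, $\hat x'$
and $T$ to $Y\times S^2$ are pulled back from $Y$, so the products vanish.
\end{proof}

Thus $H$ and $G^\pm$ can be discarded in all triple products and in all
values of $P$. In particular, $\hat K$ can be replaced with $\xi$.

\begin{prop}\label{p:rel}
The cubic form of $\cZ$ satisfies the following relations.
\begin{enumerate}
\item $\xi_i\xi_j\xi_k=0$ if $i,j,k$ are distinct.
\item $\xi_j^2\,\xi=0$ for every $j$.
\item $\xi_j^2\,\xi_i=0$ if $m_j>m_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $L=L_0+G^-$, where $L_0$ is one of the classes
\[
-H+\sum_{i\in I}E_i\ \ (I\subset\{1,\ldots,n\}),\qquad
-E_j,\qquad E_i-E_j\ \ (m_j>m_i).
\]
In each case $L^2-K\cdot L=-2$, so $\chi(L)=\chi(K-L)=0$. We verify the
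hypotheses of Proposition~\ref{p:van} for $L$ and $\cC^+$, and for $K-L$ and
$\cC^-$.

By the construction of $\cS'$, the class
\[
[\omega]=H-\sum_j\varepsilon_jE_j-\varepsilon(G^++G^-),\qquad
1\gg\varepsilon_1\gg\ldots\gg\varepsilon_n\gg\varepsilon>0,
\]
is relatively ample. So it is represented by a smooth family of K\"ahler
forms over $D_1$. Over $D_2$ we have the families $\cC^\pm\subset\cS^\flat$,
which consist of complex curves over the equator.

We have $L\cdot[\omega]<0$ in all three cases. In the third case this is
because $m_j>m_i$ implies $j<i$ by \eqref{e:order}, and hence
$\varepsilon_j\gg\varepsilon_i$. The number $L\cdot\Sigma^+=L_0\cdot A$
equals $-d+\sum_{i\in I}m_i$, $-m_j$ or $m_i-m_j$, respectively, and is
negative. Therefore $SW^+(L)=0$.

Next, $(K-L)\cdot H$ is $-2$ or $-3$. It follows that $(K-L)\cdot[\omega]<0$
and that
\[
(K-L)\cdot\Sigma^-=3(K-L)\cdot H<0 .
\]
Therefore $SW^+(K-L)=0$, and so $SW^-(L)=0$. Theorem~\ref{t:wall} now gives
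$P(2\hat L-\hat K)=0$. By Lemma~\ref{l:outer}, this says that $P$ vanishes
at the points
\begin{equation}\label{e:zeros}
-\xi+2\sum_{i\in I}\xi_i,\qquad -\xi-2\xi_j,\qquad
-\xi+2\xi_i-2\xi_j\ \ (m_j>m_i).
\end{equation}

For distinct $i,j,k$, the alternating sum of the values of $P$ at the points
of the first type with $I\subset\{i,j,k\}$ is $\pm48\,\xi_i\xi_j\xi_k$. This
proves (1). For the other two relations we use the identity
\[
P(z+2\xi_j)-2P(z)+P(z-2\xi_j)=24\,\xi_j^2z .
\]
For $z=-\xi$ all three arguments occur in \eqref{e:zeros}, which gives (2).
The same is true for $z=-\xi+2\xi_i$ when $m_j>m_i$, and together with (2)
this gives (3).
\end{proof}

Define a symmetric bilinear form on the span of the $\xi_j$ by
\[
Q(z,z')=\Big(\sum_i m_i\xi_i\Big)\,z\,z' .
\]

\begin{prop}\label{p:pos}
The form $Q$ is positive semidefinite. If $Q(\xi_j,\xi_j)=0$, then $u^*E_j$
has degree zero on every $\rho$--exceptional curve.
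\end{prop}
\begin{proof}
The map $u\colon\widetilde\cC\to\cS'$ of \eqref{e:rho} and the inclusion
$\cC\subset\cS^\flat$ agree over $\partial\Delta$. They glue to a map
\[
v\colon V=\widetilde\cC\cup(-\cC)\longrightarrow\cZ
\]
of a closed oriented 4--manifold. The cycle $v(V)$ meets a general fiber in
a curve of class $\Sigma^+$. It misses the double of any section of $\cN$
which is disjoint from $\cC$, and all doubled sections of $\cN$ are
homologous to $\{pt\}\times S^2$. Hence $v_*[V]$ is Poincar\'e dual to
$\hat\Sigma^+$, and by Lemma~\ref{l:outer}
\[
Q(z,z)=-\hat\Sigma^+z^2=-(v^*z)^2 .
\]

The manifold $V$ is obtained by complex blow--ups from the double
$V_0=\cC\cup(-\cC)\cong\Sigma^+\times S^2$. Accordingly, there is an
orthogonal decomposition $v^*z=z_0+z_1$, where $z_0$ is pulled back from
$V_0$ and $z_1$ lies in the negative definite span of the
$\rho$--exceptional curves. Evaluating on a doubled section of $\cC\cap\cN$
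shows that $z_0$ vanishes on $\{pt\}\times S^2$. So $z_0$ is pulled back
from $\Sigma^+$, and $z_0^2=0$. Thus $Q(z,z)=-z_1^2\geq0$. Equality means
that $z_1=0$, that is, $v^*z$ vanishes on all $\rho$--exceptional curves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:res}]
By relations (2) and (3) of Proposition~\ref{p:rel},
\[
Q(\xi_j,\xi_j)=\sum_i(m_i-m_j)\,\xi_i\xi_j^2
=\sum_{i:\ m_i>m_j}(m_i-m_j)\,\xi_i\xi_j^2 .
\]
If $m_i>m_j$, then relations (1) and (3) give
\[
Q(\xi_i,\xi_j)=m_i\,\xi_i^2\xi_j+m_j\,\xi_i\xi_j^2=m_j\,\xi_i\xi_j^2 .
\]
Combining the two formulas, we get
\begin{equation}\label{e:ind}
m_j\,Q(\xi_j,\xi_j)=\sum_{i:\ m_i>m_j}(m_i-m_j)\,Q(\xi_i,\xi_j).
\end{equation}

We claim that $Q(\xi_j,\xi_j)=0$ for all $j$, and argue by induction on $j$.
By \eqref{e:order} only indices $i<j$ occur on the right side of
\eqref{e:ind}; for $j=1$ the sum is empty. For these indices
$Q(\xi_i,\xi_i)=0$ by induction. Since $Q$ is semidefinite, this implies
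$Q(\xi_i,\xi_j)=0$. As $m_j>0$, the claim follows.

By Proposition~\ref{p:pos} the hypothesis of Lemma~\ref{l:crit} is
satisfied. That lemma, applied to the families before the additional
blow--ups, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If there is a simultaneous resolution $\widetilde\cX$ after a base change of
degree $N$, then $\widetilde\cX$ can serve as $\cX^\flat$, and so $\psi^N=1$.

Conversely, suppose that $\psi$ has finite order. Extend the smoothing to
$\cS$ by Lemma~\ref{l:glob}. Make a base change whose degree is divisible by
the order of $\psi$, and over which all the points $p_j$ are defined. The
monodromy is then trivial, so Theorem~\ref{t:res} provides a simultaneous
resolution of $\cS$. Its restriction over $\cX$ is a simultaneous resolution
of the smoothing. The reformulation in terms of the Artin component is
Artin's theorem \cite{Ar}.
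\end{proof}

\end{document}
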